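\documentclass[11pt, letterpaper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=red]{hyperref}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage[text={6.5in,9in}]{geometry}

\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1. }\em}{\smallskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\def\P{{\sf P}}
\def\AC{{\sf AC}}
\def\LTF{{\sf LTF}}
\def\XOR{{\sf XOR}}
\def\MOD{{\sf MOD}}
\def\IP{{\sf IP}}
\def\PH{{\sf PH}}
\def\PSPACE{{\sf PSPACE}}
\def\SWAP{{\sf SWAP}}
\def\eps{\varepsilon}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\cN{{\mathcal N}}
\DeclareMathOperator{\cost}{cost}

\title{Exponential Lower Bounds for Constant-Depth Circuits\\ over Threshold Gates, via Razborov Rigidity}
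\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One of the oldest designs for a neural network is a layer of linear threshold gates followed by a few layers of ANDs and ORs. We prove exponential size lower bounds for such networks computing an explicit function, at every constant depth and with arbitrary real weights.
\begin{itemize}
\item For distinct primes $p$ and $q$, inner product modulo $q$ needs size $2^{\Omega(n^{1/(2d)})}$ in circuits that have a bottom layer of threshold gates and then $d$ layers of AND, OR and $\MOD_p$ gates. In particular, inner product modulo 2 is not in $\AC^0\circ\LTF$ or in $\AC^0\circ\XOR$.
\item For odd $p$, a function in $\P$ needs size $2^{n^{\Omega(1)}}$ even when \emph{two} layers of threshold gates are allowed, provided the first layer has at most $n^{3/2-\eps}$ gates.
\item Over every field of characteristic other than two, a constant fraction of the entries of the $2^n\times 2^n$ Walsh--Hadamard matrix must be changed to bring its rank down to $2^{\sqrt n/2}$. So the matrix is rigid in Razborov's sense. It follows that $\PH^{cc}\neq\PSPACE^{cc}$, and that inner product has Arthur--Merlin communication complexity $\Omega(\sqrt n)$.
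\end{itemize}
All of these results rest on a theorem from a 2026 OpenAI preprint, which we cite and do not reprove: the asymptotic spectrum of tensors contains Euclidean planes. Our key step shows that a low-rank approximation to a Fourier matrix would let two crossing wires in the plane be simulated by wires of smaller total length.
\end{abstract}

\thispagestyle{empty}
\newpage
\setcounter{page}{1}

\section{Introduction}

A \emph{linear threshold function} (LTF) is the indicator of a halfspace $\{z\in\{0,1\}^n : \sum_i w_iz_i\ge t\}$, where $w_1,\ldots,w_n,t$ are arbitrary reals. The limits of one LTF are well understood. Much less is known once a large number of them feed into further computation. Kane and Williams~\cite{KW16} showed that an explicit function needs $n^{3/2-o(1)}$ gates in $\LTF\circ\LTF$ circuits. Ten years later, this is still the largest known exponent for a function in $\P$.

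The difficulty does not come only from the weights in the upper layers. Let $\AC^0_d[p]\circ\LTF$ denote the circuits with one bottom layer of LTFs, followed by $d$ layers of unbounded fan-in AND, OR and $\MOD_p$ gates, with negations anywhere. With $d=2$ and no modular gates, these circuits compute unions of polytopes. Superpolynomial lower bounds are known against $\AC^0_d[p]\circ\LTF$ for functions in large classes such as {\sf NEXP}~\cite{Wil14}. For a function in $\P$ we know of no published superpolynomial bound, even at $d=2$.

The natural candidate for a hard function is inner product. For a prime $q$ and $x,y\in\{0,1\}^n$, let $\IP_q(x,y)=1$ if and only if $\sum_i x_iy_i\not\equiv 0\pmod q$. Whether $\IP_2$ has small $\AC^0$ circuits over a layer of \emph{parity} gates is already a well-known question~\cite{SV12,CGJWX18}. Both problems would be settled by a solution to an older one, posed by Razborov~\cite{Raz89}: find an explicit $N\times N$ matrix that stays far from all matrices of rank $2^{(\log\log N)^{O(1)}}$.

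\subsection{Our Results}

We solve Razborov's problem and derive the circuit lower bounds from it. Every lower bound stated in this section uses Theorem~\ref{flat}, which is due to OpenAI~\cite{OAI26a}; we return to this dependence below.

\begin{theorem}\label{main}
Fix distinct primes $p,q$ and a depth $d\ge1$. Every $\AC^0_d[p]\circ\LTF$ circuit computing $\IP_q$ on $2n$ bits has size $2^{\Omega(n^{1/(2d)})}$. This remains true if the bottom layer may also contain exact threshold gates and arbitrary symmetric gates.
\end{theorem}

Parity is symmetric, so $\IP_2$ needs exponential size in $\AC^0\circ\XOR$. Taking $d=2$ gives a lower bound of $2^{\Omega(n^{1/4})}$ for unions of polytopes. The same bound holds for decision lists of exact threshold queries, because such a list is an OR of ANDs of its queries and their negations. Chattopadhyay and Mande~\cite{CM18} singled out these lists as a subclass of $\LTF\circ\LTF$ that the sign-rank method cannot handle.

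We also obtain an average-case bound.

\begin{theorem}\label{avg}
Fix an odd prime $p$ and a depth $d\ge1$. A circuit of size $s$ as in Theorem~\ref{main} agrees with $\IP_2$ on at most a $1/2+O(\log^{d+1}(s)/\sqrt n)$ fraction of inputs.
\end{theorem}

\paragraph{A Second Layer of Thresholds.} Combining our method with the random restriction lemma of~\cite{KW16}, we can place an exponential-size $\AC^0[p]$ circuit on top of two threshold layers. Only the first layer has to be small.

\begin{theorem}\label{two-layers}
For every $\eps\in(0,1)$ there is a function $W\in\P$ with the following property. For every odd prime $p$ and every $d\geq1$, each $\AC^0_d[p]\circ\LTF\circ\LTF$ circuit that computes $W$ on $2n$ bits, and has at most $n^{3/2-\eps}$ gates in its first layer, has size $2^{\Omega(n^{\eps/(6d)})}$.
\end{theorem}

\paragraph{Rigidity and Communication.} The Walsh--Hadamard matrix is $H_n(x,y)=(-1)^{\langle x,y\rangle}$, for $x,y\in\{0,1\}^n$. Throughout the paper we put $\eta:=2^{-1024}$. We have not tried to optimize this constant.

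\begin{theorem}\label{rigid}
Let $n\ge512$.
\begin{enumerate}
\item[(a)] Over any field of characteristic other than two, every matrix of rank at most $2^{\sqrt n/2}$ differs from $H_n$ in more than an $\eta$ fraction of its entries.
\item[(b)] For a fixed odd prime $p$, every matrix of rank $r\geq 1$ over $\F_p$ agrees with $H_n$ in at most a $1/2+O(\log(rn)/\sqrt n)$ fraction of its entries.
\end{enumerate}
\end{theorem}

The rank in part (a) is nearly the best possible. Alman and Williams~\cite{AW17} showed that changing any fixed positive fraction of the entries can reduce the rank of $H_n$ to $2^{O(\sqrt n\log n)}$.

Razborov's motive was a question of Babai, Frankl and Simon~\cite{BFS86}: does the polynomial hierarchy of communication complexity equal its polynomial space? Theorem~\ref{rigid} answers it.

\begin{corollary}\label{cc}
For every fixed $d$, the $\Sigma_d$ communication complexity of $\IP_2$ is $\Omega(n^{1/(2d)})$. Hence $\PH^{cc}\ne\PSPACE^{cc}$. The Arthur--Merlin communication complexity of $\IP_2$, and that of its negation, is $\Omega(\sqrt n)$.
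\end{corollary}

\paragraph{What Is Cited and What Stays Open.} Theorem~\ref{flat} comes from a preprint, and we have not verified its proof. We use only its planar case, on sets of fourteen points. Tomar~\cite{Tom26} records that case as ``Hypothesis F'', and a reader who prefers to treat it as a hypothesis should read our lower bounds as conditional on it. Apart from this theorem, the proofs use only the Razborov--Smolensky polynomials and, for Theorem~\ref{two-layers}, the restriction lemma of~\cite{KW16}.

We do not prove a superpolynomial lower bound for general $\LTF\circ\LTF$ circuits. The question in~\cite{KW16} of whether they compute $\IP_2$ in polynomial size remains open.

\subsection{Intuition}

It is well known that a small $\AC^0[p]\circ\LTF$ circuit, viewed as a matrix, agrees with a low-rank matrix on most entries~\cite{Raz89,AW17}. So the work lies in ruling out a decomposition $H_n=L+S$ in which $L$ has low rank and $S$ is supported on a small constant fraction of the entries.

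Think of a matrix $M$ as a gate on two registers, which multiplies the basis state $(x,y)$ by $M(x,y)$. Three copies of the gate $H_n$, with changes of basis on single registers in between, exchange the two registers. Draw this circuit in the plane, running upwards in a tall and narrow rectangle of width about $a$. Charge a wire that carries $b$ bits $b$ times its Euclidean length. Theorem~\ref{flat} says that this charge cannot be evaded by linear algebra: if a network of wires is a sum of a few tensors, each built from some other network, then one of those networks costs almost as much as the original.

The exchange consists of two diagonal wires of $n$ bits each. By Pythagoras, they cost about $a^2n$ more than two vertical wires. Now compare the two parts of the supposed decomposition.
\begin{itemize}
\item If $L$ has rank $2^R$, its gate needs two vertical wires and a horizontal wire of $R$ bits. The extra cost is about $aR$.
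\item If $S$ has density $2^{-k}$, we bend the two wires towards each other and merge them for half of the way up. Bending costs about $a^2n$. On the merged stretch the pair $(x,y)$ is known to lie in the support of $S$, which saves $k$ bits along a constant length.
\end{itemize}
Choose $a$ so that $a^2n$ is a large constant. If $R$ is a small multiple of $\sqrt n$ and $k$ is a still larger constant, then both parts are too cheap, and we have a contradiction. The saving from sparsity is only a constant number of bits, and it suffices because the cost of bringing two $n$-bit registers together is \emph{quadratic} in the distance between them.

\paragraph{Comparison with OpenAI and Tomar.} The idea of placing two copies of each index of a matrix at the corners of a rectangle, and pricing the resulting tensor by Euclidean lengths, is due to OpenAI~\cite{OAI26b}, as described in~\cite[Section 1.4]{Tom26}. Thin rectangles and exchanges of registers also appear in those works. From the same planar theorem, Tomar derives rigidity $(N^2/r)2^{\Omega(\sqrt{\log r})}$ at rank $r$. At the ranks in Theorem~\ref{rigid}(a), this is a $2^{-\Theta(\sqrt n)}$ fraction of the entries. He also proves $2^{\Omega(n)}$ lower bounds for $\MOD_p\circ\LTF$ and for exact sums of LTFs, which are stronger than ours for those two models. Those bounds apply to a function in $\AC^0$, so they cannot survive added layers of ANDs and ORs. Our new ingredient is the merged network for the sparse part (Lemma~\ref{sparse}). It allows a constant fraction of errors, and that is what constant-depth circuits require.

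\section{Preliminaries}

Logarithms are to base two, and $J$ denotes an all-ones matrix. Constants hidden in asymptotic notation may depend on the fixed parameters $p$, $q$, $d$ and $\eps$.

\paragraph{Circuits.} The size of a circuit is its number of gates, with the input variables counted as gates. A gate may read any gate in an earlier layer, and negations do not count towards the depth. A $\MOD_p$ gate tests whether its number of true inputs is nonzero modulo $p$. An exact threshold gate tests an equation $\sum_iw_iz_i=t$ with real coefficients. A symmetric gate in the bottom layer computes any function of the number of true literals in a fixed set of literals.

\paragraph{Polynomials and Rank.} We use the polynomial method in its standard form.

\begin{theorem}[Razborov~\cite{Raz87}, Smolensky~\cite{Smo87}]\label{RS}
Let $C$ be an $\AC^0_d[p]$ circuit with at most $s$ gates, and let $0<\delta\le1/2$. There is a distribution on polynomials $P$ over $\F_p$, of degree $O(\log^{d-1}(s/\delta)\cdot\log(1/\delta))$, such that $\Pr[P(z)\ne C(z)]\le\delta$ for every Boolean input $z$.
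\end{theorem}

To see this degree bound, recall that one AND or OR gate has a random polynomial of degree $O(\log(1/\gamma))$ with error $\gamma$, and that a $\MOD_p$ gate has exact degree $p-1$. Use $\gamma=\delta/2$ at the output gate and $\gamma=\delta/(2s)$ at the other gates.

\begin{lemma}\label{poly-rank}
Let $M_1,\ldots,M_t$ be matrices of the same shape and of rank at most $r$, and let $P$ be a polynomial of degree at most $\Delta$. Applying $P$ entrywise to $M_1,\ldots,M_t$ gives a matrix of rank at most $(tr+1)^{\Delta}$.
\end{lemma}

\begin{proof}
Write each $M_i$ as a sum of $r$ matrices of rank at most one, and expand $P$. The result is a linear combination of entrywise products of at most $\Delta$ of these $tr$ matrices. There are at most $(tr+1)^\Delta$ such products, and each has rank at most one.
\end{proof}

\paragraph{Tensors and Spectral Points.} Fix a field $K$ and a finite set $V$. A \emph{$V$-tensor} is an element $T\in\bigotimes_{v\in V}U_v$, where each \emph{leg} $U_v$ is a finite-dimensional vector space over $K$. Legs that we do not mention are one-dimensional. We write $T'\le T$, and call $T'$ a \emph{restriction} of $T$, if $T'$ is obtained by applying a linear map to each leg of $T$. The product $T\boxtimes T'$ has legs $U_v\otimes U_v'$, and the direct sum $T\oplus T'$ has legs $U_v\oplus U'_v$. Restrictions are preserved by products. Let $\mathbf 1$ be the tensor $1\otimes\cdots\otimes1$, all of whose legs are $K$.

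Following Strassen~\cite{Str88}, a \emph{spectral point} is a map $\Phi$ from $V$-tensors to the nonnegative reals such that
\[
\Phi(\mathbf 1)=1,\qquad \Phi(T\oplus T')=\Phi(T)+\Phi(T'),\qquad \Phi(T\boxtimes T')=\Phi(T)\Phi(T'),
\]
and $\Phi(T')\le\Phi(T)$ whenever $T'\le T$. For distinct $u,v\in V$, the \emph{wire of dimension $D$} from $u$ to $v$ is the tensor $E_{uv}(D)=\sum_{i=1}^D(e_i)_u\otimes(e_i)_v$.

\begin{theorem}[OpenAI~{\cite[Theorem 1.2]{OAI26a}}, planar case]\label{flat}
Let $K$ be an algebraically closed field, and let $V$ be a finite set of at least two points in $\R^2$. There are a spectral point $\Phi$ for $V$-tensors over $K$ and a real number $\lambda>0$ such that
\[
\Phi(E_{uv}(2))=2^{\lambda|u-v|}\qquad\text{for all distinct }u,v\in V,
\]
where $|u-v|$ is Euclidean distance.
\end{theorem}

We take the formulation of this result from~\cite[Hypothesis F]{Tom26}. There the whole plane carries a compatible family of \emph{prices} (scaled logarithms of spectral points), in which a wire of dimension two costs its length. Theorem~\ref{flat} is the restriction of that statement to a finite set, with the scale left unspecified.

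A \emph{network} $\cN$ on $V\subset\R^2$ is a finite list of wires. Let $E(\cN)$ be their product under $\boxtimes$, and let
\[
\cost(\cN):=\sum_{E_{uv}(D)\in\cN}|u-v|\cdot\log D.
\]
We say that $\cN$ \emph{realizes} a tensor $T$ if $T\le E(\cN)$. The next lemma is the only place where we use Theorem~\ref{flat}.

\begin{lemma}\label{length}
Let $K$ and $V$ be as in Theorem~\ref{flat}, and suppose that $V$ has a spanning tree of total length at most $\Lambda$. Let $\cN$ be a network with $E(\cN)=T_1+\cdots+T_t$, where each $T_i$ is realized by a network of cost at most $c$. Then
\[
\cost(\cN)\le c+\Lambda\log t.
\]
\end{lemma}

\begin{proof}
Take $\Phi$ and $\lambda$ from Theorem~\ref{flat}. The $j$th power of $E_{uv}(D)$ is $E_{uv}(D^j)$. In the restriction order it lies between the powers of $E_{uv}(2)$ with exponents $\lfloor j\log D\rfloor$ and $\lceil j\log D\rceil$. Letting $j\to\infty$ gives $\Phi(E_{uv}(D))=D^{\lambda|u-v|}$. Hence $\Phi(E(\cN'))=2^{\lambda\cost(\cN')}$ for every network $\cN'$.

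Next we bound $\lambda$ from below. Put a wire of dimension two on each edge of the spanning tree. At each vertex, apply the linear map that sends $e_i\otimes\cdots\otimes e_i$ to $e_i$ for $i=1,2$ and sends all other basis vectors to zero. The tree is connected, so the result is $\mathbf1\oplus\mathbf1$. Therefore $2=\Phi(\mathbf1\oplus\mathbf1)\le2^{\lambda\Lambda}$, that is, $1/\lambda\le\Lambda$.

Finally, $T_1+\cdots+T_t\le T_1\oplus\cdots\oplus T_t$, by adding the $t$ components on every leg. So $2^{\lambda\cost(\cN)}\le\sum_i\Phi(T_i)\le t\cdot2^{\lambda c}$. Taking logarithms and dividing by $\lambda$ proves the lemma.
\end{proof}

\paragraph{A Short History of the Problems.} Depth-two threshold circuits for $\IP_2$ need exponential size when the weights are small in both layers~\cite{HMPST93}, in the output gate~\cite{Nis93}, or in the bottom layer~\cite{FKLMSS01}. For unrestricted weights, besides the bound of~\cite{KW16}, Chen, Tal and Wang~\cite{CTW26} proved a bound of $n^{5/2-\eps}$ gates for a function in ${\sf E}^{\sf NP}$. Williams~\cite{Wil14} proved that {\sf NEXP} has no polynomial-size ${\sf ACC}^0\circ\LTF$ circuits. Alman, Chan and Williams~\cite{ACW16} allowed two threshold layers, with $n^{2-\eps}$ gates in the first, for a function in ${\sf E}^{\sf NP}$. Theorems~\ref{main} and~\ref{two-layers} are counterparts of these two results for functions in $\P$ and prime moduli. For $\IP_2$ in $\AC^0\circ\XOR$ of general constant depth, the bounds of~\cite{CGJWX18} are slightly superlinear.

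The classical bound for explicit matrices says that $\Omega((N^2/r)\log(N/r))$ entries must be changed to reach rank $r$~\cite{Fri93,SSS97}. It gives a constant fraction only at constant rank. Alman~\cite{Alm26} recently obtained constant-fraction rigidity for $H_n$ at a rank superlogarithmic in $N$, though still short of Razborov's range. Rigid matrices in that range had been constructed with the help of an {\sf NP} oracle~\cite{AC19,BHPT20}. For the link between rigidity and $\PH^{cc}$, see~\cite{Raz89,Wun12}. For the open status of Arthur--Merlin lower bounds, see~\cite{GPW18}.

\section{Rigidity of Fourier Matrices}

We prove a slightly more general form of Theorem~\ref{rigid}(a), so that we can later treat every prime $p$. Let $q$ be a prime, let $G=(\Z/q\Z)^m$, and let $N=|G|$. Let $K$ be a field containing a primitive $q$th root of unity $\omega$; in particular, its characteristic is not $q$. The \emph{Fourier matrix} of $G$ is $\chi(x,y)=\omega^{\langle x,y\rangle}$. When $q=2$ it equals $H_m$.

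\begin{theorem}\label{fourier}
Suppose $N\ge2^{512}$. Every matrix over $K$ of rank at most $2^{\sqrt{\log N}/2}$ differs from $\chi$ in more than $\eta N^2$ entries.
\end{theorem}

Rank does not change under field extension, so we assume in this section that $K$ is algebraically closed.

\paragraph{Matrices as Gates.} For a $G\times G$ matrix $M$, define the operator $D_M$ on $K^G\otimes K^G$ by
\[
D_M(e_x\otimes e_y)=M(x,y)\,e_x\otimes e_y .
\]
Note that $D_M$ is linear in $M$. Call an operator \emph{local} if it is the tensor product of two operators on $K^G$. Let $\SWAP$ be the operator $e_x\otimes e_y\mapsto e_y\otimes e_x$. The following is the familiar exchange of two registers by three controlled additions.

\begin{lemma}\label{swap}
There are local operators $U_0,U_1,U_2,U_3$ with $\SWAP=U_3D_\chi U_2D_\chi U_1D_\chi U_0$.
\end{lemma}

\begin{proof}
Let $Fe_y=\sum_z\chi(y,z)e_z$. This operator is invertible because $N\neq0$ in $K$. Since $\chi(x,z)\chi(y,z)=\chi(x+y,z)$, we have $D_\chi(e_x\otimes Fe_y)=e_x\otimes Fe_{x+y}$. So $(I\otimes F^{-1})D_\chi(I\otimes F)$ acts on basis states by $(x,y)\mapsto(x,x+y)$. Likewise $(F^{-1}\otimes I)D_\chi(F\otimes I)$ acts by $(x,y)\mapsto(x+y,y)$. Negating the first register is a local operation. The sequence
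\[
(x,y)\mapsto(x,x+y)\mapsto(-x,x+y)\mapsto(y,x+y)\mapsto(-y,x+y)\mapsto(-y,x)\mapsto(y,x)
\]
uses three additions and three such negations.
\end{proof}

\paragraph{The Layout.} Put $b:=\log N$ and $a:=8/\sqrt b$, so that $a^2b=64$ and $a\le1/2$. Our set $V$ consists of the fourteen points
\[
A_j=(-a,j),\quad B_j=(a,j)\quad(0\le j\le3),\qquad
O_j^-=(0,j+\tfrac14),\quad O_j^+=(0,j+\tfrac34)\quad(0\le j\le2).
\]
They lie in three vertical columns, of heights $3$, $3$ and $5/2$. The segments $A_0O_0^-$ and $B_0O_0^-$ join the columns, and each has length less than $3/4$. So $V$ has a spanning tree of length at most $10$.

Let $P$ be an operator on $K^G\otimes K^G$, and let $0\le i<j\le3$. We write $P[i,j]$ for the $V$-tensor that has the inputs of $P$ at height $i$ and its outputs at height $j$:
\[
P[i,j]:=\sum_{x,y,x',y'\in G}P_{(x',y'),(x,y)}\;(e_x)_{A_i}\otimes(e_y)_{B_i}\otimes(e_{x'})_{A_j}\otimes(e_{y'})_{B_j}.
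\]
This is linear in $P$. For local operators $U,U'$, any operator $Q$, and heights $i<j<k$, we have
\begin{equation}\label{compose}
(U'PU)[i,j]\le P[i,j]\qquad\text{and}\qquad(QP)[i,k]\le P[i,j]\boxtimes Q[j,k].
\end{equation}
The first restriction applies the factors of $U'$, and the transposes of the factors of $U$, to the four legs. The second applies, at each of $A_j$ and $B_j$, the functional that sends $e_x\otimes e_{x'}$ to $1$ if $x=x'$ and to $0$ otherwise.

We now give a cheap network for each part of a decomposition.

\begin{lemma}\label{lowrank}
Let $L$ have rank at most $r$, where $r\geq1$ is an integer. For $j\in\{0,1,2\}$, the tensor $D_L[j,j+1]$ is realized by a network of cost $2b+2a\log r$.
\end{lemma}

\begin{proof}
Write $L(x,y)=\sum_{i=1}^rf_i(x)g_i(y)$. Use wires of dimension $N$ on $A_jA_{j+1}$ and $B_jB_{j+1}$, and a wire of dimension $r$ on $A_jB_j$. This network has the stated cost, and its tensor is
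\[
\sum_{x,y,i}(e_x\otimes e_i)_{A_j}\otimes(e_y\otimes e_i)_{B_j}\otimes(e_x)_{A_{j+1}}\otimes(e_y)_{B_{j+1}}.
\]
Apply $e_x\otimes e_i\mapsto f_i(x)e_x$ at $A_j$, and $e_y\otimes e_i\mapsto g_i(y)e_y$ at $B_j$. The result is $D_L[j,j+1]$.
\end{proof}

\begin{lemma}\label{sparse}
Let $S$ have at most $2^{-k}N^2$ nonzero entries, where $0\le k\le2b$. For $j\in\{0,1,2\}$, the tensor $D_S[j,j+1]$ is realized by a network of cost at most $2b+8a^2b-k/2$.
\end{lemma}

\begin{proof}
Choose a nonempty set $Z\subseteq G\times G$ that contains the support of $S$ and has at most $2^{-k}N^2$ elements. Use wires of dimension $N$ on the four segments $A_jO_j^-$, $B_jO_j^-$, $O_j^+A_{j+1}$ and $O_j^+B_{j+1}$. On $O_j^-O_j^+$ use a wire whose basis is indexed by $Z$. The tensor of this network is the sum, over $x,y,x',y'\in G$ and $z\in Z$, of
\[
(e_x)_{A_j}\otimes(e_y)_{B_j}\otimes(e_x\otimes e_y\otimes e_z)_{O_j^-}\otimes(e_{x'}\otimes e_{y'}\otimes e_z)_{O_j^+}\otimes(e_{x'})_{A_{j+1}}\otimes(e_{y'})_{B_{j+1}}.
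\]
At $O_j^-$, apply the functional that sends $e_x\otimes e_y\otimes e_z$ to $S(x,y)$ if $z=(x,y)$, and to $0$ otherwise. At $O_j^+$, apply the functional that sends $e_{x'}\otimes e_{y'}\otimes e_z$ to $1$ if $z=(x',y')$, and to $0$ otherwise. Only the terms with $(x,y)=(x',y')=z\in Z$ survive, and they sum to $D_S[j,j+1]$.

Each slanted segment has length $\sqrt{1/16+a^2}\le1/4+2a^2$, and the central segment has length $1/2$. So the cost is at most
\[
4b\left(\tfrac14+2a^2\right)+\tfrac12(2b-k)=2b+8a^2b-k/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fourier}]
Suppose that $\chi=L+S$, where $L$ has rank at most $2^{\sqrt b/2}$ and $S$ has at most $2^{-1024}N^2$ nonzero entries. Fix $j\in\{0,1,2\}$. By Lemma~\ref{lowrank}, $D_L[j,j+1]$ is realized at cost at most $2b+a\sqrt b=2b+8$. By Lemma~\ref{sparse} with $k=1024$, $D_S[j,j+1]$ is realized at cost at most $2b+512-512=2b$.

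Substitute $D_\chi=D_L+D_S$ into Lemma~\ref{swap}. This gives
\[
\SWAP[0,3]=\sum_{M_1,M_2,M_3\in\{L,S\}}\big(U_3D_{M_3}U_2D_{M_2}U_1D_{M_1}U_0\big)[0,3].
\]
By \eqref{compose}, each of these eight terms is a restriction of $D_{M_1}[0,1]\boxtimes D_{M_2}[1,2]\boxtimes D_{M_3}[2,3]$. So it is realized by the union of three of the networks above, at cost at most $6b+24$.

On the other hand, $\SWAP[0,3]=E(\cN)$, where $\cN$ consists of two wires of dimension $N$, on the diagonals $A_0B_3$ and $B_0A_3$. Since $a\le1/2$, we have $(3+a^2/2)^2\le9+4a^2$, and therefore
\[
\cost(\cN)=2b\sqrt{9+4a^2}\ge6b+a^2b=6b+64.
\]
But Lemma~\ref{length}, with $\Lambda=10$ and $t=8$, gives $\cost(\cN)\le6b+24+30=6b+54$. This is a contradiction.
\end{proof}

The case $q=2$ is Theorem~\ref{rigid}(a).

\subsection{Correlation with Low-Rank Matrices}

Over a fixed finite field, we can raise $\eta$ to nearly $1/2$. The argument combines two known devices: the random self-reducibility of $H_n$~\cite{AW17}, and interpolation on the likely values of a sum~\cite{AW15}.

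\begin{reminder}{Theorem~\ref{rigid}(b)}
For a fixed odd prime $p$, every matrix of rank $r\ge1$ over $\F_p$ agrees with $H_n$ in at most a $1/2+O(\log(rn)/\sqrt n)$ fraction of its entries.
\end{reminder}

\begin{proof}
Let $L$ be such a matrix, and put $L'(x,y):=1-2(L(x,y)-1)^{p-1}$. Then $L'$ has entries $\pm1$, and it agrees with $H_n$ wherever $L$ does. By Lemma~\ref{poly-rank}, its rank is at most $r':=(r+1)^{p-1}$. Let $1/2+\gamma$ be the exact fraction of entries on which $L'$ agrees with $H_n$. We may assume $\gamma\ge1/\sqrt n$.

For uniformly random $u,v\in\F_2^n$, consider the matrix
\[
(x,y)\mapsto L'(x+u,y+v)\,H_n(x,v)\,H_n(u,y)\,H_n(u,v).
\]
It has the same rank as $L'$. By bilinearity of the inner product, each of its entries equals the corresponding entry of $H_n$ with probability exactly $1/2+\gamma$. Take $t:=\lceil1/(\eta\gamma^2)\rceil$ independent copies $L_1,\ldots,L_t$, and let $M_i:=(J+L_i)/2$. Each $M_i$ is a $0/1$ matrix of rank at most $r'+1$.

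Let $Y(x,y)$ be the number of indices $i$ with $M_i(x,y)=1$. Its mean is $t/2+\gamma tH_n(x,y)$, and its variance is at most $t/4$. By Chebyshev's inequality, it is at distance less than $\gamma t$ from its mean with probability at least $1-\eta$. In that event $Y(x,y)$ lies in the interval $I:=(t/2-2\gamma t,\,t/2+2\gamma t)$, and it exceeds $t/2$ exactly when $H_n(x,y)=1$.

The interval $I$ contains at most $\Delta+1$ integers, where $\Delta:=\lfloor4\gamma t\rfloor=O(1/\gamma)$. By Newton interpolation, there are integers $c_0,\ldots,c_\Delta$ such that, on these integers, $\sum_jc_j\binom Yj$ equals $1$ for $Y>t/2$ and $-1$ otherwise. Now $\binom Yj$ is the $j$th elementary symmetric polynomial in the entries of $M_1,\ldots,M_t$. Reducing modulo $p$ and applying Lemma~\ref{poly-rank}, we get a random matrix of rank at most $(t(r'+1)+1)^\Delta$ whose entries are each correct with probability at least $1-\eta$.

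For some outcome, this matrix differs from $H_n$ in at most an $\eta$ fraction of entries. Part (a) then gives $\Delta\log(t(r'+1)+1)>\sqrt n/2$. Since $t=O(n)$, we conclude that $\gamma=O(\log(rn)/\sqrt n)$.
\end{proof}

\section{Lower Bounds for Inner Product}

We turn to circuits. The reduction to rigidity follows Razborov~\cite{Raz89}, and the low-rank approximation of threshold gates is of the kind used in~\cite{AW17}. We give it in a form that covers all of our bottom gates at once.

\begin{definition}
A Boolean matrix has at most $t$ \emph{alternations} if its rows can be ordered so that every column changes value at most $t$ times.
\end{definition}

A matrix of the form $\varphi(f(x)+g(y))$, where $f$ and $g$ are real-valued and $\varphi:\R\to\{0,1\}$ changes value at most $t$ times, has at most $t$ alternations: order the rows by $f$. So an LTF has at most one alternation, an exact threshold gate has at most two, and a symmetric gate on $2n$ variables has at most $2n$. These bounds still hold if $x$ and $y$ are first encoded by arbitrary separate maps. A combinatorial rectangle has at most one alternation.

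\begin{lemma}\label{approx}
Let $s\ge2$ and $0<\delta\le1/2$. Let $C$ be an $\AC^0_d[p]$ circuit of size at most $s$. Let $M$ be obtained by applying $C$ entrywise to Boolean $X\times Y$ matrices, each with at most $s$ alternations. Then $M$ agrees on at least a $1-\delta$ fraction of entries with a matrix over $\F_p$ of rank
\[
2^{O(\log^d(s/\delta)\cdot\log(1/\delta))}.
\]
\end{lemma}

\begin{proof}
Put $\theta:=\delta/(2s^2)$. Take one input matrix, order its rows as in the definition, and cut them into consecutive groups of $\lceil\theta|X|\rceil$ rows (the last group may be shorter). Replace every row by the first row of its group. The new matrix is Boolean and has rank at most $\lceil1/\theta\rceil$. In any column, at most $s$ groups are non-constant, and each of them has fewer than $\theta|X|$ changed entries. So at most an $s\theta=\delta/(2s)$ fraction of the entries has changed.

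Do this for each input matrix. There are at most $s$ of them, so the output of $C$ changes on at most a $\delta/2$ fraction of entries. By Theorem~\ref{RS} and averaging, some polynomial of degree $\Delta=O(\log^{d-1}(s/\delta)\log(1/\delta))$ agrees with $C$ on the new matrices at all but a $\delta/2$ fraction of entries. By Lemma~\ref{poly-rank}, the matrix it defines has rank at most $(s\lceil1/\theta\rceil+1)^\Delta$.
\end{proof}

\begin{reminder}{Theorem~\ref{main}}
Fix distinct primes $p,q$ and a depth $d\ge1$. Every $\AC^0_d[p]\circ\LTF$ circuit computing $\IP_q$ on $2n$ bits has size $2^{\Omega(n^{1/(2d)})}$. This remains true if the bottom layer may also contain exact threshold gates and arbitrary symmetric gates.
\end{reminder}

\begin{proof}
Let $C$ be such a circuit, of size $s\geq2n$, with $n$ large. Put $m:=\lfloor n/(q-1)^2\rfloor-1$ and $G:=(\Z/q\Z)^m$.

For $\xi\in\{0,\ldots,q-1\}$, define Boolean vectors $u(\xi)$ and $v(\xi)$ indexed by the pairs $(i,i')\in\{1,\ldots,q-1\}^2$. The entry of $u(\xi)$ is $1$ when $i\le\xi$, and the entry of $v(\xi)$ is $1$ when $i'\le\xi$. Then $\langle u(\xi),v(\zeta)\rangle=\xi\zeta$.

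Fix $j\in\Z/q\Z$. Given $x,y\in G$, append the coordinate $-j$ to $x$ and the coordinate $1$ to $y$. Encode the coordinates of the first vector by $u$ and those of the second by $v$, and pad both to $n$ bits with zeros. On this input, $C$ outputs $0$ exactly when $\langle x,y\rangle=j$. Let $M_j$ be the $G\times G$ matrix of these outputs. Over the algebraic closure of $\F_p$, the Fourier matrix of $G$ is
\[
\chi=\sum_{j\in\Z/q\Z}\omega^j(J-M_j).
\]
Each bottom gate and each input variable of $C$ gives a matrix with at most $s$ alternations. Apply Lemma~\ref{approx} to each $M_j$, with $\delta=\eta/q$, and substitute the approximations into this sum. We obtain a matrix of rank $2^{O(\log^ds)}$ that differs from $\chi$ in at most an $\eta$ fraction of entries. By Theorem~\ref{fourier}, $\log^ds=\Omega(\sqrt m)=\Omega(\sqrt n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{avg}]
Suppose the circuit agrees with $\IP_2$ on a $1/2+\gamma$ fraction of inputs. Apply Lemma~\ref{approx} with $\delta=1/n$. Since $s\ge2n$, the resulting matrix $L$ has rank $2^{O(\log^{d+1}s)}$. The matrix $J-2L$ agrees with $H_n$ on at least a $1/2+\gamma-1/n$ fraction of entries. Theorem~\ref{rigid}(b) now gives $\gamma=O(\log^{d+1}(s)/\sqrt n)$.
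\end{proof}

\subsection{Communication Lower Bounds}

We use the standard combinatorial definitions~\cite{BFS86,GPW18}. A \emph{$\Sigma_d$ protocol} of cost $c$ is a depth-$d$ formula of alternating ORs and ANDs, with fan-in at most $2^c$, whose leaves are rectangles or complements of rectangles. The class $\PH^{cc}$ consists of the functions with such protocols for some constant $d$ and polylogarithmic $c$. An \emph{Arthur--Merlin protocol} of cost $c$ is a distribution on unions of at most $2^c$ rectangles, which gives the correct value on each input with probability at least $2/3$.

\begin{proof}[Proof of Corollary~\ref{cc}]
We work over $\F_3$ and assume $c\ge1$. If $L$ approximates the Boolean matrix of $\IP_2$, then $J-2L$ approximates $H_n$ with the same errors.

A $\Sigma_d$ protocol of cost $c$ is a circuit of size $2^{O(c)}$ over rectangles. Lemma~\ref{approx} with $\delta=\eta$ approximates it by a matrix of rank $2^{O(c^d)}$. So $c^d=\Omega(\sqrt n)$, by Theorem~\ref{rigid}(a). Thus $\IP_2\notin\PH^{cc}$. On the other hand, $\IP_2\in\PSPACE^{cc}$~\cite{BFS86}.

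Now take an Arthur--Merlin protocol of cost $c$. For a large enough odd constant $t$, the majority of $t$ independent samples errs on each input with probability at most $\eta/2$. Fix samples whose majority errs on at most an $\eta/2$ fraction of inputs. By Lemma~\ref{approx} with $d=1$ and $\delta=\eta/(2t)$, each sample is approximated by a matrix of rank $2^{O(c)}$. The majority of $t$ bits is a polynomial of degree at most $t$. So Lemma~\ref{poly-rank} gives a matrix of rank $2^{O(c)}$ that errs on at most an $\eta$ fraction of inputs. Hence $c=\Omega(\sqrt n)$. For the negation of $\IP_2$, subtract this matrix from $J$.
\end{proof}

\section{Lower Bounds with Two Threshold Layers}

Two threshold layers can compute $\IP_2$ with $O(n)$ gates once an OR is placed on top, so we need a different function. We use the function $B_n$ of Kane and Williams with a much longer address, and with the small-bias space given by the powering construction of Alon, Goldreich, H{\aa}stad and Peralta~\cite{AGHP92}.

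\begin{definition}
Fix $\eps\in(0,1)$, and let $\ell:=\lfloor n^{\eps/3}\rfloor$. Identify $\F_2^\ell$ with the field $\F_{2^\ell}$ through a basis over $\F_2$. The function $W$ takes two strings $x,w\in\{0,1\}^n$. The string $x$ defines the polynomial $P_x(T)=\sum_{i=1}^nx_iT^{i-1}$. Split $w$ into $2\ell$ blocks of $\lfloor n/(2\ell)\rfloor$ bits, ignoring any bits left over. The parities of the blocks form a pair $(\alpha,z)\in\F_2^\ell\times\F_2^\ell$. Set
\[
W(x,w):=\langle P_x(\alpha),z\rangle\bmod2.
\]
\end{definition}

The field can be constructed in deterministic polynomial time~\cite{Sho90}, so $W\in\P$. We need the following restriction lemma.

\begin{lemma}[Kane and Williams~\cite{KW16}]\label{restrict}
Split the $n$ variables of an LTF into $k$ blocks of equal size. In each block, leave one uniformly chosen variable free, and set all other variables to independent uniform bits. The restricted function is non-constant with probability $O(k/\sqrt n)$.
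\end{lemma}

The plan is to find a large set of strings $x$ on which every first-layer gate depends on only one of the two sides. The second layer then behaves like a bottom layer. Hashing shows that any such large set still contains a copy of inner product.

\begin{reminder}{Theorem~\ref{two-layers}}
For every odd prime $p$ and every $d\ge1$, each $\AC^0_d[p]\circ\LTF\circ\LTF$ circuit that computes $W$ on $2n$ bits, and has at most $n^{3/2-\eps}$ gates in its first layer, has size $2^{\Omega(n^{\eps/(6d)})}$.
\end{reminder}

\begin{proof}
Let the circuit have size $s$. Assume $n$ is large, so that $\ell\ge4\log n$. Set the ignored bits of $w$ to zero; at least $n/2$ bits of $w$ remain.

\emph{Restricting the first layer.} Choose a restriction $\rho$ of $w$ as in Lemma~\ref{restrict}, using the $2\ell$ blocks from the definition of $W$. Let $y\in\{0,1\}^{2\ell}$ denote the free variables. Up to negations determined by $\rho$, they equal $(\alpha,z)$. Call a first-layer gate \emph{active} for $x$ if it is a non-constant function of $y$ once $x$ and $\rho$ are fixed.

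For each $x$, the expected number of active gates is $O(n^{3/2-\eps}\ell/\sqrt n)=o(n/\ell)$. By averaging and Markov's inequality, we can fix $\rho$ so that at least half of all $x$ have at most $n/(8\ell)$ active gates.

As $x$ varies, the weights of a gate on $y$ stay the same, and only its threshold moves. So each gate computes at most $2^{2\ell}$ different non-constant functions of $y$. Let the \emph{record} of $x$ be the set of its active gates, together with the functions that they compute. The number of records with at most $n/(8\ell)$ active gates is at most
\[
\big(n^{3/2}2^{2\ell}+1\big)^{n/(8\ell)}\le\big(2^{4\ell}\big)^{n/(8\ell)}=2^{n/2}.
\]
Hence some set $X$ of at least $2^{n/2-1}$ strings has a common record.

On $X\times\{0,1\}^{2\ell}$, the active gates depend only on $y$, and the other first-layer gates depend only on $x$. So every second-layer gate tests an inequality $f(x)+g(y)\ge0$, for some real functions $f$ and $g$. The same is true of the first-layer gates and of the input variables. Thus every matrix read by the $\AC^0_d[p]$ part of the circuit has at most one alternation.

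\emph{Finding inner product.} Let $m:=\lfloor\ell/4\rfloor$. Choose $\alpha\in\F_{2^\ell}$ and a matrix $R\in\F_2^{\ell\times m}$ uniformly and independently, and define $h(x):=R^{\sf T}P_x(\alpha)\in\F_2^m$. For $x\ne x'$, the polynomial $P_x-P_{x'}$ has fewer than $n$ roots. Therefore
\[
\Pr[h(x)=h(x')]\le n2^{-\ell}+2^{-m}\le2^{-3m}+2^{-m}.
\]
Also $1/|X|\le2^{-3m}$. So we can fix $\alpha$ and $R$ such that two independent uniform elements of $X$ have the same value of $h$ with probability at most $2^{-m}(1+2^{1-2m})$. By the Cauchy--Schwarz inequality,
\[
|h(X)|\ge\frac{2^m}{1+2^{1-2m}}\geq 2^m-2^{1-m}>2^m-1 .
\]
That is, $h$ maps $X$ onto $\F_2^m$.

For each $u\in\F_2^m$, choose $x_u\in X$ with $h(x_u)=u$. For each $v\in\F_2^m$, let $y_v$ be the assignment to the free variables that makes the block parities equal to $(\alpha,Rv)$. On the input $(x_u,y_v)$ the circuit outputs
\[
\langle P_{x_u}(\alpha),Rv\rangle=\langle h(x_u),v\rangle=\langle u,v\rangle\pmod2.
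\]
So the $2^m\times2^m$ matrix of $\IP_2$ is computed by an $\AC^0_d[p]$ circuit of size at most $s$, applied to matrices with at most one alternation. Lemma~\ref{approx} with $\delta=\eta$ and Theorem~\ref{rigid}(a) give $\log^ds=\Omega(\sqrt m)=\Omega(n^{\eps/6})$, as required.
\end{proof}

\section{Conclusion}

We end with four questions that our results leave open.
\begin{enumerate}
\item Does $\IP_2$ need superpolynomial size in $\LTF\circ\LTF$? Lemma~\ref{approx} cannot be extended to majority gates in the upper layers, since $\IP_2$ has depth-three majority circuits of linear size. It would suffice to prove Theorem~\ref{rigid}(a) for real matrices that match $H_n$ only in \emph{sign}. Our proof uses exact equality in the identity of Lemma~\ref{swap}.
\item Can the advantage in Theorem~\ref{avg} be reduced to $n^{-\omega(1)}$ for circuits of polynomial size? This would allow a majority gate of polynomial fan-in at the output.
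\item Is some explicit $2^n\times2^n$ matrix at constant relative distance from all matrices of rank $2^{n^{1/2+\gamma}}$, for a fixed $\gamma>0$? By~\cite{AW17}, the Walsh--Hadamard matrix is not.
\item Is there a direct proof of Lemma~\ref{length} for the fourteen-point layout used here? It would make all of our lower bounds independent of the general theory in~\cite{OAI26a}.
\end{enumerate}

\end{document}
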